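\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[ruled,linesnumbered,vlined]{algorithm2e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator*{\avg}{avg}

\title{Learning Deep Networks and Polynomials of Many Relevant Dimensions}
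\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Polynomial regression learns a Lipschitz function of an $n$-dimensional Gaussian input to squared error $\epsilon$ in time $n^{O(1/\epsilon)}$. Algorithms whose exponent does not grow with the accuracy are known mainly for targets that depend on few directions and for special shallow networks. Is a fixed exponent possible for deep, wide networks, which depend on every direction?

We show that it is, in the sense of smoothed analysis. Take any ReLU network of depth $L$ whose weight matrices have operator norm at most $B$, and add independent $\N(0,\sigma^2)$ noise to its biases. We learn the resulting network from standard Gaussian examples in time $C(L,B,\sigma,\epsilon)\cdot n^{O(1)}$. The exponent is universal and the bound does not depend on the width. When the mean of the input is perturbed instead, we learn networks with smooth activations \emph{agnostically} within a bound of the same form. In that model we also agnostically learn all degree $d$ polynomials whose partial derivatives span a space of dimension $s$, in time $C(d,\sigma,\epsilon)\cdot(n+s)^{O(1)}$. These include low-rank polynomials, sparse polynomials in an unknown basis, and depth-three arithmetic circuits with product fan-in $d$.

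The algorithm estimates Hermite tensors one order at a time. The key structural result is that, at a random shift, the low-rank part of each Hermite tensor lies near the tangent space to the tree tensor networks at an approximation of the preceding one. This requires no assumption on condition numbers.
\end{abstract}

\tableofcontents

\section{Introduction}

Suppose we receive examples $(x,y)$ with $x\sim\N(0,I_n)$ and wish to predict $y$. The most general method available is to fit a polynomial. Degree $d$ costs $n^{O(d)}$ time, and the degree must grow as the target error shrinks.

Chen and Meka \cite{CM20} asked for natural settings in which the exponent can be made independent of $d$. They found one: polynomials that depend on a few unknown directions. They also asked which other succinctly described tensors can be found faster than they can be written down. Their approach led to a fixed-parameter algorithm for deep ReLU networks \cite{CKM21}, whose cost is a fixed polynomial in $n$ times a factor exponential in the number of neurons.

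A network with $n$ neurons per layer has no small set of relevant directions, and for it that factor is exponential in $n$. We study networks whose width is unrestricted and whose complexity is controlled only by depth and operator norms.

\begin{definition}
Let $B\ge1$. An \emph{$(L,B)$-network} is a function $f(x)=\ip{a}{h_L}$, where
\[
h_0=x\in\R^n,\qquad h_\ell=\phi_\ell(W_\ell h_{\ell-1}+b_\ell)\quad(1\le\ell\le L),
\]
$\|a\|\le B$, and $\|W_\ell\|_{\op}\le B$. The map $\phi_\ell$ applies a $1$-Lipschitz function to each coordinate, and this function may vary from neuron to neuron. Widths and biases are arbitrary. Given a sequence $\mathbf c=(c_j)_{j\ge2}$, the network is \emph{$\mathbf c$-smooth} if every activation is infinitely differentiable, with $j$th derivative bounded by $c_j$.
\end{definition}

\begin{question}\label{q:main}
Can $(L,B)$-networks be learned from independent Gaussian examples in time $C\cdot n^{c_0}$, where $c_0$ is universal and $C$ depends on neither the dimension nor the width?
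\end{question}

\paragraph{Learning Without a Hidden Subspace}
The class contains $n^{-1/2}\sum_{i\le n}\pm\mathrm{ReLU}(\ip{w_i}{x}+b_i)$ for any orthonormal basis $(w_i)$. Here every direction is relevant, and no fixed degree achieves every accuracy. The class also contains deep compositions of such layers and convolutional layers of bounded norm. With high probability it contains networks of width $\Theta(n)$ with the usual Gaussian initialization. Reducing the dimension of the input does not help with these targets.

\paragraph{Smoothed Analysis}
Worst-case versions of Question~\ref{q:main} meet known obstacles. For statistical query algorithms, agnostically learning even one sigmoid unit under $\N(0,I_n)$ requires an exponent that grows with the accuracy \cite{GGK20,DKPZ21}. The hard instances rely on the vanishing of many low-order moments. We therefore allow a random perturbation, drawn once before learning starts, of either the biases or the mean of the input.

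\subsection{Main Results}

Our main result answers Question~\ref{q:main} for networks with perturbed biases. Throughout, $c_0$ denotes a universal constant.

\begin{theorem}\label{thm:relu}
For all $L,B\ge1$ and $\sigma,\epsilon,\delta\in(0,1)$ there are $C=C(L,B,\sigma,\epsilon,\delta)$ and an algorithm with the following guarantee. Let $f$ be obtained from an arbitrary $(L,B)$-network by adding an independent $\N(0,\sigma^2)$ variable to every bias. The algorithm takes $Cn^4$ examples $(x,f(x)+\zeta)$, where $x\sim\N(0,I_n)$ and $\zeta$ is independent noise with $\E\zeta=0$ and $\E\zeta^4\le1$. It runs in time $Cn^{c_0}$ and outputs an arithmetic circuit $h$ such that
\[
\E_x(f(x)-h(x))^2\le\epsilon
\]
with probability at least $1-\delta$ over the perturbation, the examples and its own coins.
\end{theorem}

The weights are not perturbed. They may have any signs and be singular, and the algorithm is not told the widths or the activations. Our other two results allow arbitrary labels.

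\begin{definition}[Shift model]\label{def:shift}
An adversary fixes a \emph{labeling rule}, that is, a distribution over real labels for each point of $\R^n$. Then $\mu\sim\N(0,\sigma^2I_n)$ is drawn once. Each example is a pair $(x,y)$, where $x\sim\N(0,I_n)$ and $y$ is a label for the point $\mu+x$. We write
\[
\err(h)=\E[(y-h(x))^2\mid\mu],\qquad \opt(\mathcal F)=\inf_{f\in\mathcal F}\err(f),\qquad M=\big(\E(y-\E y)^4\big)^{1/4}.
\]
The expectations defining $M$ include the choice of $\mu$, and we assume $M<\infty$.
\end{definition}

This is agnostic learning under $\N(\mu,I_n)$, with the inputs recentered. Both classes below are invariant under translation.

\begin{theorem}\label{thm:smooth}
Consider the shift model with $M\le1$, and let $\mathcal F$ be the class of $\mathbf c$-smooth $(L,B)$-networks. For $\sigma,\epsilon,\delta\in(0,1)$ there are $C=C(L,B,\mathbf c,\sigma,\epsilon,\delta)$ and an algorithm that takes $Cn^4$ examples, runs in time $Cn^{c_0}$, and with probability at least $1-\delta$ outputs $h$ with $\err(h)\le\opt(\mathcal F)+\epsilon$.
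\end{theorem}

\begin{theorem}\label{thm:poly}
Consider the shift model with $M\le1$. Let $\mathcal F$ be the class of polynomials of degree at most $d$ whose partial derivatives of all orders span a space of dimension at most $s$. For $\sigma,\epsilon,\delta\in(0,1)$ there is an algorithm that runs in time $C(d,\sigma,\epsilon,\delta)\,(n+s)^{c_0}$ and with probability at least $1-\delta$ outputs $h$ with $\err(h)\le\opt(\mathcal F)+\epsilon$.
\end{theorem}

Theorem~\ref{thm:smooth} covers sigmoid, tanh, softplus and, after rescaling, GELU units. In Theorem~\ref{thm:poly}, a polynomial of $r$ relevant directions has $s\le\binom{r+d}{d}$. A sum of $t$ products of $d$ affine forms has $s\le t2^d$. So the running time is a fixed polynomial in $t$, even when $t\gg n$.

\begin{remark}
The constants are very large, and the hypotheses are not networks. The constant in the underlying Theorem~\ref{thm:fit} is triply exponential in the degree. The perturbation has constant size in each coordinate and may change the function substantially; it is the perturbed function that we learn. For noiseless low-rank polynomials, \cite{CM20} need no perturbation, use nearly linearly many examples and have polylogarithmic dependence on $1/\epsilon$. Theorem~\ref{thm:poly} does not recover those features.
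\end{remark}

\subsection{Related Work}

\paragraph{Multi-Index Models}
Work following \cite{CM20,CKM21} has produced general and robust algorithms for functions of few directions, including under non-Gaussian inputs \cite{DIKR25,DKM26,DIKM26}. Their bounds are superpolynomial in the number of relevant directions, which in our setting is $n$.

\paragraph{Wide Networks}
With one hidden layer and Gaussian inputs, polynomial time is known for non-degenerate or smoothed weights \cite{ATV21}, and recently for positive output weights \cite{DDWZ26,Zhe26}. Kernel methods \cite{ZLJ16} handle depth for inputs of bounded norm, but do not give a fixed exponent when $\|x\|\approx\sqrt n$. Daniely, Srebro and Vardi \cite{DSV23b} learn \emph{random} networks of constant depth, with an exponent that grows with $1/\epsilon$. They also show that, assuming local pseudorandom generators, depth-three ReLU networks with smoothed parameters cannot be learned under Gaussian inputs in time polynomial in all parameters \cite{DSV23a}. That result uses polynomially large weights and inverse polynomial perturbations. We know of no earlier algorithm with a universal exponent for the classes in Theorems~\ref{thm:relu} and~\ref{thm:smooth}.

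\paragraph{Random Shifts}
Kalai, Samorodnitsky and Teng \cite{KST09} learn decision trees and DNFs under smoothed product distributions by growing the set of large Fourier coefficients one variable at a time. Our induction on the order is modeled on theirs, but we have no basis in which the target is sparse. Cornacchia, Mikulincer and Mossel \cite{CMM25} show that a random shift makes Gaussian single-index models easy to learn. Shifts are also used to concentrate rank in low-order coefficients in identity testing \cite{ASS13}. For classes like that of Theorem~\ref{thm:poly}, the partial derivative method gives learners that use queries \cite{KS06}. Polynomials that are sparse in the standard basis can be learned from random examples \cite{APVZ14}.

\paragraph{Tensor Networks}
Several of our tools are known. The tree format and leaves-to-root truncation are from \cite{HK09,Gra10}, and the tangent spaces of this format are described in \cite{UV13}. Our routine \textsc{Compress} is a classical counterpart of agnostic tomography for matrix product and tree states \cite{BBK25,CMS26}. Passing from agnostic learning of a class to learning its bounded combinations is standard; see \cite{AD26} for tensor networks. The use of rank-one estimators and nested subspaces to avoid writing down Hermite tensors comes from \cite{LL22,DK25}. Our choice of rank is the Hilbert space regularity argument of \cite{LS07}. The new ingredients are the tangent space estimate of Section~\ref{sec:lift}, which lets a single shift take the place of queries, and the width-independent structure theorem of Section~\ref{sec:networks}.

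\section{Outline of Algorithm and Analysis}

We work in the shift model. Let $T_k(\mu)$ be the $k$th Hermite tensor of the labels. It has $n^k$ entries, but its projection onto any \emph{given} subspace of polynomial dimension can be estimated from polynomially many examples. The task is to find the right subspace.

\subsection{Gaining One Order at a Time}

The Hermite tensors satisfy $T_{k+1}=\nabla_\mu T_k$. Suppose that for every $\mu$ the tensor $T_k(\mu)$ has low rank across each cut of a binary tree on its legs. Then $T_k(\mu)$ moves inside a variety of polynomial dimension. At a generic $\mu$ the ranks are locally constant, so each slice of $T_{k+1}(\mu)$ is a tangent vector at $T_k(\mu)$. That tangent space can be computed from $T_k(\mu)$ alone.

This suggests the algorithm \textsc{TangentLift}: estimate $T_k$, compress it to low rank, and estimate $T_{k+1}$ inside the resulting tangent space. The algorithm sees data from only one value of $\mu$. Other values appear only in the analysis.

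\subsection{Avoiding Condition Numbers: A Toy Calculation}

Tangent spaces are unstable when singular values are small. A perturbation bound would lose a power of the rank at every order, and would bring back an exponent that grows with $k$. We need an argument in which neither ranks nor singular values appear.

Consider a line of matrices $A(t)=A_0+tV$. Let $P_t$ and $Q_t$ project onto the column and row spaces of $A(t)$. The part of $V$ that is not tangent at $A(t)$ is $(I-P_t)V(I-Q_t)$. For two \emph{different} times,
\[
(I-P_t)V(I-Q_{t'})=\frac{(I-P_t)\big(A(t)-A(t')\big)(I-Q_{t'})}{t-t'}=0 .
\]
A decoupling inequality (Lemma~\ref{lem:decouple}) transfers this to equal times. Over any $D$ distinct times, the average of $\|(I-P_t)V(I-Q_t)\|^2$ is at most $4\|V\|^2/\sqrt D$. This argument tolerates errors in $A(t)$, and it applies at every cut of a tree.

With arbitrary labels, $T_k$ need not be close to low rank. We therefore measure errors only against low-rank test tensors. Choosing the rank at random from a geometric sequence ensures that the residual is small against all the tests that the proof uses.

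\subsection{From Networks to Trees}

The chain rule writes a derivative of a smooth network as a sum over trees. Each term is built from bounded matrices and entrywise products. Such a term has bounded Frobenius norm, and it has nuclear norm $O(\sqrt n)$ across each cut of its tree, whatever the width. For ReLU networks we treat the bias perturbations as additional Gaussian inputs and move the higher derivatives onto their density. Finally, a Frank--Wolfe iteration combines the estimates for different trees into one hypothesis.

\paragraph{Roadmap}
Section~\ref{sec:prelim} sets up notation. Sections~\ref{sec:compress}, \ref{sec:lift} and~\ref{sec:fit} analyze the three routines and prove a general learning theorem. Section~\ref{sec:networks} shows that networks satisfy its hypothesis. Section~\ref{sec:finish} deduces the main results.

\section{Notations and Preliminaries}\label{sec:prelim}

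For tensors, $\|\cdot\|$ is the Frobenius norm. For functions, $\|\cdot\|_2$ is the $L^2$ norm under the standard Gaussian. Given a tensor $A$ of order $k$ and $S\subseteq[k]$, the \emph{flattening} $A_S$ is the matrix whose rows are indexed by the legs in $S$ and whose columns are indexed by the remaining legs. Its nuclear norm is $\|A_S\|_*$.

We write $A(v_1,\dots,v_k)=\ip{A}{v_1\otimes\dots\otimes v_k}$, and a \emph{circuit for $A$} is an arithmetic circuit computing this form. If $Z$ has order $j$, then $A[Z]$ is the contraction of the last $j$ legs of $A$ with $Z$. For a standard Gaussian vector $z$,
\begin{equation}\label{eq:slice}
\E\ip{A[z]}{A'[z]}=\ip{A}{A'} .
\end{equation}
All projectors are orthogonal, and $P\le P'$ denotes inclusion of ranges. An operator on some of the legs acts as the identity on the others.

Running times count real arithmetic operations. We allow Gaussian draws at unit cost and eigendecompositions of symmetric matrices at polynomial cost.

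\subsection{Hermite Tensors}

Define symmetric tensors $H_k(x)$ by $e^{\ip{t}{x}-\|t\|^2/2}=\sum_k\ip{H_k(x)}{t^{\otimes k}}/k!$. For square-integrable $f$, put $\hat f_k=\E[f(x)H_k(x)]$. The following facts are standard; see for example \cite{Jan97,BGL14}.

\begin{fact}\label{fact:hermite}
We have $f=\sum_k\ip{\hat f_k}{H_k}/k!$ and $\|f\|_2^2=\sum_k\|\hat f_k\|^2/k!$. The tensor $\hat f_k$ is the $k$th derivative of $t\mapsto\E f(x+t)$ at $t=0$. If $f$ is $K$-Lipschitz, then $\sum_{k>d}\|\hat f_k\|^2/k!\le K^2/d$. If $f$ is smooth and $f,\nabla f,\nabla^2f$ are square-integrable, then
\begin{equation}\label{eq:bochner}
\E\big(\operatorname{tr}\nabla^2f-\ip{x}{\nabla f}\big)^2=\E\|\nabla^2f\|^2+\E\|\nabla f\|^2 .
\end{equation}
\end{fact}

\begin{fact}[Hypercontractivity]\label{fact:hyper}
If $p$ has degree at most $k$ and $q\ge2$, then $(\E|p|^q)^{1/q}\le(q-1)^{k/2}\|p\|_2$.
\end{fact}

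We use a rank-one substitute for $H_k$. Given $x$, draw independent standard Gaussian vectors $g_1,\dots,g_k$ with average $\bar g$, and set
\[
x^{(i)}=x/\sqrt k+g_i-\bar g,\qquad R_k(x)=k^{k/2}\,x^{(1)}\otimes\dots\otimes x^{(k)} .
\]

\begin{lemma}\label{lem:split}
If $x$ is standard Gaussian, then $x^{(1)},\dots,x^{(k)}$ are independent standard Gaussians and $\E[R_k(x)\mid x]=H_k(x)$.
\end{lemma}

\begin{proof}
The first claim follows by computing covariances. Since $x=\sum_ix^{(i)}/\sqrt k$, independence gives
\[
\E\big[R_k(x)e^{\ip{t}{x}-\|t\|^2/2}\big]=t^{\otimes k}=\E\big[H_k(x)e^{\ip{t}{x}-\|t\|^2/2}\big].
\]
These exponentials span a dense subspace of $L^2$.
\end{proof}

\subsection{Hermite Tensors in the Shift Model}

Let $f(u)$ be the mean label at $u$, and put $T_k(\mu)=\E[yH_k(x)\mid\mu]$. The function $f(\mu+\cdot)$ is square-integrable for every $\mu$, since $\N(\mu,I)$ has bounded density with respect to $\N(0,(1+\sigma^2)I)$. By Fact~\ref{fact:hermite}, $T_k$ is the $k$th derivative of the smooth function $\mu\mapsto\E_xf(\mu+x)$. Hence, for $k\ge1$,
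\begin{equation}\label{eq:T}
\nabla T_k=T_{k+1},\qquad \E\|T_k(\mu)\|^2\le k!\,\E\Var(y\mid\mu)\le k!\,M^2 .
\end{equation}
From $2N$ fresh examples $(x_t,y_t),(x'_t,y'_t)$ we form the estimate
\[
\widetilde T_k=\frac1N\sum_{t=1}^N(y_t-y'_t)R_k(x_t).
\]

\begin{lemma}\label{lem:estimate}
Let $\Gamma$ be a projector of rank at most $D$, which may depend on $\mu$ and on earlier examples. Then $\E\|\Gamma(\widetilde T_k-T_k(\mu))\|^2\le4(3k)^kDM^2/N$.
\end{lemma}

\begin{proof}
Condition on $\mu$ and $\Gamma$. The estimate is unbiased by Lemma~\ref{lem:split}. For a unit tensor $A$, Fact~\ref{fact:hyper} gives $\E\ip{A}{R_k}^4\le(3k)^{2k}$. By Cauchy--Schwarz, the variance of $(y-y')\ip{A}{R_k}$ is at most $(3k)^k\,\E[(y-y')^4\mid\mu]^{1/2}$. Sum over an orthonormal basis of the range of $\Gamma$, average over $\mu$, and use $\E(y-y')^4\le16M^4$.
\end{proof}

\subsection{Trees and Tensor Norms}

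A \emph{tree on $[k]$} is a rooted binary tree whose leaves are labeled $1,\dots,k$. We identify a node with the set $S$ of leaves below it, and write $S',S''$ for its children. A node is \emph{inner} if it is neither a leaf nor the root. There are fewer than $k$ inner nodes, and at most $(2k)^k$ trees. The \emph{restriction} of a tree to $[j]$ is the tree whose nodes are the nonempty sets $S\cap[j]$.

\begin{definition}
For a tree $\T$, let $\rank_\T(A)=\max_{S\in\T}\rank(A_S)$. The \emph{weak norm} of a tensor $G$ is
\[
\|G\|_{\T,r}=\max\{\ip{G}{A}:\ \|A\|\le1,\ \rank_\T(A)\le r\}.
\]
\end{definition}

Tree rank is subadditive. The tensors of tree rank at most $r$ form a closed cone, so
\begin{equation}\label{eq:dist}
\min_{\rank_\T(X)\le r}\|G-X\|^2=\|G\|^2-\|G\|_{\T,r}^2 ,
\end{equation}
and a minimizer has norm at most $\|G\|$. We always take $r\ge n$, so the leaves impose no constraint.

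\begin{definition}
Let $\tn{A}_{\T,s}$ be the larger of $\|A\|$ and $\max_{S\in\T}\|A_S\|_*/\sqrt s$. The \emph{tree norm} of $A$ is
\[
\tn{A}_s=\min\Big\{\sum_\T\tn{A^\T}_{\T,s}:\ A=\sum_\T A^\T\Big\},
\]
where $\T$ ranges over all trees on $[k]$. Let $\PP(d,s,\Lambda)$ be the class of polynomials $p$ on $\R^n$ of degree at most $d$ with $\tn{\hat p_k}_s\le\Lambda$ for $1\le k\le d$.
\end{definition}

Note that $\tn{A}_s=\|A\|$ whenever $\rank_\T(A)\le s$ for some $\T$.

\subsection{Nested Subspaces}\label{sec:nested}

A \emph{nested family} assigns $U_S=\R^n$ to each leaf and a subspace $U_S\subseteq U_{S'}\otimes U_{S''}$ to each inner node. Let $P_S$ project onto $U_S$. These projectors commute, since disjoint nodes use different legs and $R\subseteq S$ implies $P_S\le P_R$. Put
\[
\Pi=\prod_{S\text{ inner}}P_S,\qquad \Delta_S=P_{S'}P_{S''}-P_S\quad(S\text{ inner}).
\]
Then $\Delta_S$ is a projector, $\Delta_S\le I-P_S$, and $\Delta_S\le P_R$ for every node $R\subsetneq S$.

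Suppose every $U_S$ has dimension at most $m$. Then each tensor in the range of $\Pi$ has tree rank at most $m$. It can be stored in \emph{tree format} with $O(km^3)$ numbers: we record an orthonormal basis of each $U_S$ in the product basis of $U_{S'}\otimes U_{S''}$, and record the tensor itself in the product basis at the root.

\begin{lemma}\label{lem:telescope}
For all tensors $G$ and $A$,
\[
\|(I-\Pi)G\|^2\le\sum_{S\text{ inner}}\|\Delta_SG\|^2,\qquad
\ip{(I-\Pi)G}{A}\le\sum_{S\text{ inner}}\|\Delta_SG_S\|_{\op}\|A_S\|_* .
\]
\end{lemma}

\begin{proof}
List the inner nodes as $S_1,S_2,\dots$ with children before parents, and let $\Pi_j=P_{S_1}\cdots P_{S_j}$. The differences $\Pi_{j-1}-\Pi_j$ are mutually orthogonal projectors with sum $I-\Pi$. Each equals $O_j\Delta_{S_j}$, where $O_j$ is the product of the earlier projectors at nodes disjoint from $S_j$. This gives the first bound. In the flattening at $S_j$, the projector $O_j$ multiplies from the right and cannot increase the operator norm. This gives the second.
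\end{proof}

\begin{corollary}\label{cor:dual}
For $r\ge n$ we have $\ip{G}{A}\le\big(\max_\T\|G\|_{\T,r}+k\sqrt{s/r}\,\|G\|\big)\tn{A}_s$.
\end{corollary}

\begin{proof}
Fix $\T$. Working upward from the leaves, let $U_S$ be spanned by the top $r$ left singular vectors of $P_{S'}P_{S''}G_S$, omitting those with singular value zero. Then $\|\Delta_SG_S\|_{\op}\le\|G\|/\sqrt r$. Since $\Pi G$ has tree rank at most $r$, we have $\|\Pi G\|\le\|G\|_{\T,r}$. Apply Lemma~\ref{lem:telescope} to the term $A^\T$ of an optimal decomposition of $A$, and sum over $\T$.
\end{proof}

\section{Low-Rank Approximation via \textsc{Compress}}\label{sec:compress}

This section shows how to approximate a tensor for which we already have a circuit. No examples are used.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{\textsc{Compress}$(G,\T,r,\tau)$}
If $G$ has order $k=1$, return $G$.\;
Set $m=\lceil3k^2/\tau^2\rceil r$, and set $U_S=\R^n$ at the leaves.\;
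\For{each inner node $S$, children first}{
Let $(e_a)$ be the product basis of $U_{S'}\otimes U_{S''}$.\;
Compute a symmetric estimate $\widetilde\Sigma$ of the matrix $\Sigma_{ab}=\ip{G_S^\top e_a}{G_S^\top e_b}$.\;
Let $U_S$ be spanned by the top $m$ eigenvectors of $\widetilde\Sigma$, or by all of them if there are fewer.\;
}
Estimate the coordinates of $\Pi G$ in the product basis at the root, and return the result $X$.\;
\end{algorithm}

\begin{lemma}\label{lem:compress}
Let $r\ge n$ and $\tau\in(0,1)$. Given a circuit of size $t$ for $G$, \textsc{Compress} runs in time $2^{O(k)}m^{O(1)}t$ and returns $X$ in tree format with $\rank_\T(X)\le m$. There is a random variable $\xi\ge0$ with $\E\xi^2\le\tau^2\|G\|^2$ such that
\begin{enumerate}
\item[(a)] $\|G-X\|_{\T,r}\le\xi$;
\item[(b)] $|\ip{G-X}{X}|\le\xi\|X\|$;
\item[(c)] $\|G-X\|^2\le\|G\|^2-\|G\|_{\T,r}^2+2\xi\|G\|+\xi^2$.
\end{enumerate}
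\end{lemma}

\begin{proof}
Assume $k\ge2$. Let $g,g'$ be independent $k$-tuples of standard Gaussian vectors. By \eqref{eq:slice},
\[
G(g_S,g_{S^c})\,G(g'_S,g_{S^c})\,e_a(g_S)\,e_b(g'_S)
\]
has mean $\Sigma_{ab}$. By H\"older's inequality and Fact~\ref{fact:hyper}, its second moment is at most $7^{4k}\|G\|^4$. There are at most $m^4$ entries. Averaging $7^{4k}m^6$ fresh copies and symmetrizing therefore gives $\E\|\widetilde\Sigma-\Sigma\|_{\op}\le\|G\|^2/m$.

The matrix $\Sigma$ is positive semidefinite with trace at most $\|G\|^2$, so its $(m+1)$st eigenvalue is at most $\|G\|^2/m$. By Weyl's inequality,
\[
\E\|\Delta_SG_S\|_{\op}^2\le\|G\|^2/m+2\,\E\|\widetilde\Sigma-\Sigma\|_{\op}\le3\|G\|^2/m .
\]
At the root, $G(g)e_a(g)$ has mean $\ip{G}{e_a}$ and second moment at most $9^k\|G\|^2$. The same number of copies gives $\E\|X-\Pi G\|^2\le\|G\|^2/m$. Define
\[
\xi=\|X-\Pi G\|+\sqrt r\sum_{S\text{ inner}}\|\Delta_SG_S\|_{\op}.
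\]
Then $(\E\xi^2)^{1/2}\le k\sqrt{3r/m}\,\|G\|\le\tau\|G\|$.

Part (a) follows from Lemma~\ref{lem:telescope}. Part (b) holds because $\ip{G-X}{X}=\ip{\Pi G-X}{X}$. For (c), Lemma~\ref{lem:telescope} gives $\|G\|_{\T,r}\le\|\Pi G\|+\xi$, and hence $\|G\|_{\T,r}^2-\|\Pi G\|^2\le2\xi\|G\|$. Substitute this into $\|G-X\|^2=\|G\|^2-\|\Pi G\|^2+\|X-\Pi G\|^2$.
\end{proof}

\section{Guarantees for \textsc{TangentLift}}\label{sec:lift}

The next theorem is the core of the paper. It says that, for arbitrary labels, every Hermite tensor can be estimated in the weak norm with a universal exponent.

\begin{theorem}\label{thm:lift}
Let $\T$ be a tree on $[k]$, let $s\ge n$, and let $\sigma,\eta\in(0,1)$. For some $C\le\exp\big((2/\sigma\eta)^{2^{O(k)}}\big)$, \textsc{TangentLift}$(\T,s,\eta)$ takes $Cns^3$ examples in the shift model and runs in time $Cs^{O(1)}$. It returns a circuit for a tensor $G$ with
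\[
\E\|T_k(\mu)-G\|_{\T,s}^2\le\eta^2M^2,\qquad \E\|G\|^2\le4\,k!\,M^2 .
\]
The expectations are over $\mu$, the examples and the algorithm's coins.
\end{theorem}

We first define the tangent projector. Fix a tensor $X$ with $\rank_\T(X)\le m$, where $m\ge n$. For $F\subseteq[k]$, let $C_F$ project onto the column space of $X_F$. If $F\subseteq F'$, then $C_F$ fixes $X$ and therefore fixes each column of $X_{F'}$. Thus
\begin{equation}\label{eq:mono}
C_{F'}\le C_F\qquad\text{whenever }F\subseteq F' .
\end{equation}
For each inner node put $P_S=C_S$ and $Q_S=C_{S^c}$. These project onto the column and row spaces of $X_S$. By \eqref{eq:mono}, the $P_S$ come from a nested family. With $\Pi$ and $\Delta_S$ as in Section~\ref{sec:nested}, define
\begin{equation}\label{eq:Gamma}
\Gamma_X=\Pi+\sum_{S\text{ inner}}\Delta_SQ_S .
\end{equation}

\begin{lemma}\label{lem:projector}
The operator $\Gamma_X$ is a projector of rank at most $km^3$. For every tensor $A$:
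\begin{enumerate}
\item[(a)] $\|(I-\Gamma_X)A\|^2\le\sum_{S\text{ inner}}\|(I-P_S)(I-Q_S)A\|^2$;
\item[(b)] $\rank_\T(\Gamma_XA)\le km$;
\item[(c)] if $\rank_\T(A)\le m$, then $P_SA$ and $Q_SA$ have tree rank at most $m$ for each inner $S$.
\end{enumerate}
\end{lemma}

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{\textsc{TangentLift}$(\T^+,s,\eta)$, for a tree $\T^+$ on $[k+1]$}
If $k=0$, return $\widetilde T_1$ formed with $N=\lceil12n/\eta^2\rceil$.\;
Let $\T$ be the restriction of $\T^+$ to $[k]$.\;
Set $\rho=\eta^2/(1500(k+3)!)$, $\tau=\sigma^2\rho^8$, $\lambda=\lceil3k^2/\tau^2\rceil$, $J=\lceil1/\tau\rceil$, and $r_j=\lambda^js$.\;
$G^-\gets$ \textsc{TangentLift}$(\T,r_{J+1},\tau)$.\;
Draw $j$ uniformly from $\{0,\dots,J-1\}$.\;
$X\gets$ \textsc{Compress}$(G^-,\T,r_j,\tau)$.\;
Form $\widetilde T_{k+1}$ from fresh examples, with $N=\lceil16(3k+3)^{k+1}kr_J^3n/\eta^2\rceil$.\;
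Return $G=(\Gamma_X\otimes I)\widetilde T_{k+1}$.\;
\end{algorithm}

The following lemma says that the projection in the last line loses little.

\begin{lemma}\label{lem:main}
Let $X$ be as in \textsc{TangentLift}, and let $z\sim\N(0,I_n)$ be independent of everything else. Then
\[
\E\big\|(I-\Gamma_X)\,T_{k+1}(\mu)[z]\big\|_{\T,s}^2\le\eta^2M^2/4 .
\]
\end{lemma}

We check that the two lemmas imply the theorem, and then prove them.

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
We use induction on the order. The proof of Lemma~\ref{lem:main} will use the theorem only at order $k$. Order one is Lemma~\ref{lem:estimate}.

At order $k+1$, write $T=T_{k+1}(\mu)$ and $\Gamma=\Gamma_X\otimes I$. If $\|A\|\le1$ and $\rank_{\T^+}(A)\le s$, then $\rank_\T(A[z])\le s$ for every $z$. By \eqref{eq:slice} and Cauchy--Schwarz,
\[
\ip{T-\Gamma T}{A}=\E_z\ip{(I-\Gamma_X)T[z]}{A[z]}\le\big(\E_z\|(I-\Gamma_X)T[z]\|_{\T,s}^2\big)^{1/2}.
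\]
So Lemma~\ref{lem:main} gives $\E\|T-\Gamma T\|_{\T^+,s}^2\le\eta^2M^2/4$. The rank of $\Gamma$ is at most $kr_J^3n$, so Lemma~\ref{lem:estimate} gives $\E\|G-\Gamma T\|^2\le\eta^2M^2/4$. Both claimed bounds follow from the triangle inequality and \eqref{eq:T}.

It remains to bound the cost. Cutting the tree format of $X$ above an inner node $S$ writes $X_S$ as a sum of at most $r_J$ outer products $u_av_a^\top$. The Gram matrices of the $u_a$ and of the $v_a$ are computed by contraction along the tree. So are their inner products with product tensors. Linear algebra on these Gram matrices gives orthonormal bases for the ranges of $P_S$ and $Q_S$. By \eqref{eq:Gamma}, we can then compute $\ip{\Gamma_X(x_1\otimes\dots\otimes x_k)}{v_1\otimes\dots\otimes v_k}$ with $(kr_J)^{O(1)}$ operations. Hence $G$ has a circuit of size $N(kr_J)^{O(1)}$, \emph{regardless of the size of the circuit for $G^-$}.

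Each recursive call replaces $\eta$ by $\tau$ and multiplies the rank parameter by $\lambda^{J+1}$. Throughout the recursion the accuracy therefore stays above $(\sigma\eta/2)^{2^{O(k)}}$, and the rank stays below $Cs$. The bounds on time and examples follow after enlarging $C$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:projector}}

The projectors $\Delta_S$ and $Q_S$ act on disjoint legs, so each summand of \eqref{eq:Gamma} is a projector. Each has rank at most $m^3$, and there are at most $k$ of them.

Let $R\ne S$ be inner nodes. If one contains the other, then $\Delta_R\Delta_S=0$. If they are disjoint, then $Q_S\le P_R$ by \eqref{eq:mono}, so $\Delta_RQ_S=0$. In both cases $\Delta_R\Delta_SQ_S=0$. Also $\Delta_R\Pi=0$. The summands are therefore mutually orthogonal, $\Gamma_X$ is a projector, and
\[
\Pi\,\Gamma_X=\Pi,\qquad\Delta_S\Gamma_X=\Delta_SQ_S .
\]

For (a), put $Y=(I-\Gamma_X)A$. Then $\Pi Y=0$ and $\Delta_SY=\Delta_S(I-Q_S)A$. Apply the first bound of Lemma~\ref{lem:telescope} to $Y$, and use $\Delta_S\le I-P_S$.

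For (b), let $R$ be an inner node. A tensor fixed by $P_R$ or by $Q_R$ has rank at most $m$ across $R$. We have $\Pi\le P_R$. We also have $\Delta_SQ_S\le P_R$ if $R\subsetneq S$ or $R\cap S=\emptyset$, and $\Delta_SQ_S\le Q_R$ if $R\supseteq S$. So each summand of $\Gamma_XA$ has tree rank at most $m$.

For (c), let $F$ be $S$ or $S^c$, and let $R$ be any inner node. Some $R^*\in\{R,R^c\}$ is either contained in $F$ or disjoint from $F$. In the first case $C_FA$ is fixed by $C_{R^*}$, so its rank across $R$ is at most $m$. In the second case $C_F$ acts on just one side of the cut and does not increase the rank. \qed

\subsection{Derivatives Are Nearly Tangent}

We now make the toy calculation robust. Everything in this subsection is deterministic.

\begin{lemma}[Decoupling]\label{lem:decouple}
Let $W$ be a matrix, and let $E_1,\dots,E_D$ and $F_1,\dots,F_D$ be projectors of matching sizes. Then
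\[
\avg_i\|E_iWF_i\|^2\le4\|W\|\Big(\avg_{i,i'}\|E_iWF_{i'}\|^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\bar E$ and $\bar F$ be the two averages, and put
\[
\gamma^2=\avg_{i,i'}\|E_iWF_{i'}\|^2=\operatorname{tr}(W^\top\bar EW\bar F).
\]
For $t>0$, let $Z$ project onto the eigenvectors of $\bar F$ with eigenvalue above $t$. Then
\[
\|E_iWF_i\|^2\le2\|E_iWZ\|^2+2\|W(I-Z)F_i\|^2 .
\]
Since $Z\preceq\bar F/t$, the first term averages to at most $2\gamma^2/t$. Since $(I-Z)\bar F(I-Z)\preceq tI$, the second averages to at most $2t\|W\|^2$. Optimize over $t$.
\end{proof}

\begin{lemma}\label{lem:tangent}
Let $T(\theta)$, $0\le\theta\le\rho$, be a $C^2$ curve of tensors of order $k$. Put $V=T'(0)$ and $\theta_i=i\rho/D$ for $i\in[D]$. Let $m\ge n$ and $m'\ge(k+3)m$. Suppose that $W,X_1,\dots,X_D$ have tree rank at most $m$ and that $\|W\|\le\|V\|$. Define
\[
\kappa=\int_0^\rho\|T''(\theta)\|\,d\theta,\qquad\alpha=\|V-W\|_{\T,m'},\qquad\beta^2=\avg_i\|T(\theta_i)-X_i\|_{\T,m'}^2 .
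\]
Then
\begin{equation}\label{eq:tangent}
\avg_i\|(I-\Gamma_{X_i})T'(\theta_i)\|_{\T,m}^2\le3\kappa^2+3\alpha^2+12k\|V\|\Big(\frac{\|V\|}{\sqrt D}+\alpha+\kappa+\frac{2D\beta}{\rho}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\beta_i=\|T(\theta_i)-X_i\|_{\T,m'}$, and let $\gamma$ be the expression in the large parentheses. Fix an inner node $S$, and let $P^i,Q^i$ be the projectors $P_S,Q_S$ belonging to $X_i$. Put
\[
Y_{ii'}=(I-P^i)(I-Q^{i'})W .
\]
Expanding the product and using Lemma~\ref{lem:projector}(c) shows that $\rank_\T(Y_{ii'})\le4m\le m'$. The operator $(I-P^i)(I-Q^{i'})$ is a projector that annihilates both $X_i$ and $X_{i'}$.

Suppose $i\ne i'$, and write $Y=Y_{ii'}$. The difference quotient $(T(\theta_i)-T(\theta_{i'}))/(\theta_i-\theta_{i'})$ is within $\kappa$ of $V$. Hence
\begin{align*}
\|Y\|^2=\ip{W}{Y}&\le(\alpha+\kappa)\|Y\|+\frac{\ip{T(\theta_i)-X_i}{Y}-\ip{T(\theta_{i'})-X_{i'}}{Y}}{\theta_i-\theta_{i'}}\\
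&\le\Big(\alpha+\kappa+\frac D\rho(\beta_i+\beta_{i'})\Big)\|Y\| .
\end{align*}
For $i=i'$ we use $\|Y_{ii}\|\le\|V\|$. Minkowski's inequality now gives $\avg_{i,i'}\|Y_{ii'}\|^2\le\gamma^2$. Lemma~\ref{lem:decouple}, applied to the matrix $W_S$, gives $\avg_i\|Y_{ii}\|^2\le4\|V\|\gamma$. Summing over $S$ and using Lemma~\ref{lem:projector}(a),
\begin{equation}\label{eq:W}
\avg_i\|(I-\Gamma_{X_i})W\|^2\le4k\|V\|\gamma .
\end{equation}

Finally, let $\|A\|\le1$ and $\rank_\T(A)\le m$. By Lemma~\ref{lem:projector}(b), the tensor $(I-\Gamma_{X_i})A$ has tree rank at most $m'$, and its norm is at most one. Its inner product with $V-W$ is therefore at most $\alpha$. Since $\|T'(\theta_i)-V\|\le\kappa$, we obtain
\[
\|(I-\Gamma_{X_i})T'(\theta_i)\|_{\T,m}\le\kappa+\alpha+\|(I-\Gamma_{X_i})W\| .
\]
Square this, average over $i$, and apply \eqref{eq:W}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}

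Let $j$ be the algorithm's random index. Put
\[
m=r_{j+1},\qquad m'=r_{j+2}-r_{j+1},\qquad K=\sqrt{(k+2)!}\,M .
\]
Then $\rank_\T(X)\le m$ and $(k+3)m\le m'\le r_{J+1}$.

\paragraph{A random rank leaves a small residual.}
Let $G$ be any tensor and let $\rank_\T(Y)\le m$. Apply \eqref{eq:dist} to $G-Y$ at rank $m'$ and to $G$ at rank $m+m'$. By subadditivity of tree rank,
\begin{equation}\label{eq:gap}
\|G-Y\|_{\T,m'}^2\le\|G-Y\|^2-\|G\|^2+\|G\|_{\T,r_{j+2}}^2 .
\end{equation}
Take $G=G^-$ and $Y=X$. By Lemma~\ref{lem:compress}(c), the expectation of the right side given $G^-$ and $j$ is at most
\[
\|G^-\|_{\T,r_{j+2}}^2-\|G^-\|_{\T,r_j}^2+3\tau\|G^-\|^2 .
\]
The index $j$ is independent of $G^-$, so the average over $j$ telescopes. It is at most $(2/J+3\tau)\|G^-\|^2\le5\tau\|G^-\|^2$. Theorem~\ref{thm:lift} at order $k$ then gives
\begin{equation}\label{eq:beta}
\big(\E\|T_k(\mu)-X\|_{\T,m'}^2\big)^{1/2}\le\tau M+2\sqrt{5\tau\,k!}\,M\le6\sqrt\tau\,K .
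\end{equation}
Similarly, let $V$ be a tensor independent of $j$, and let $W$ be a nearest tensor to $V$ of tree rank at most $m$. By \eqref{eq:dist} and \eqref{eq:gap},
\begin{equation}\label{eq:alpha}
\E_j\|V-W\|_{\T,m'}^2\le\E_j\big[\|V\|_{\T,r_{j+2}}^2-\|V\|_{\T,r_{j+1}}^2\big]\le\tau\|V\|^2 .
\end{equation}

\paragraph{A stationary curve of shifts.}
Let $u,z$ be independent standard Gaussian vectors, independent of $j$, and set
\[
u_\theta=u\cos\theta+z\sin\theta,\qquad z_\theta=-u\sin\theta+z\cos\theta,\qquad T(\theta)=T_k(\sigma u_\theta).
\]
For each $\theta$, the pair $(u_\theta,z_\theta)$ has the same law as $(u,z)$. By \eqref{eq:T} and \eqref{eq:slice},
\[
T'(\theta)=\sigma\,T_{k+1}(\sigma u_\theta)[z_\theta],\qquad\E\|T'(\theta)\|^2\le\sigma^2K^2 .
\]
Write $\Phi(u)=T_k(\sigma u)$. Then
\[
T''(\theta)=\nabla^2\Phi(u_\theta)[z_\theta\otimes z_\theta-I]+\big(\nabla^2\Phi(u_\theta)[I]-\nabla\Phi(u_\theta)[u_\theta]\big).
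\]
Given $u_\theta$, the first term has mean zero and second moment $2\|\nabla^2\Phi(u_\theta)\|^2$. Applying \eqref{eq:bochner} to each entry of the second term gives
\begin{equation}\label{eq:kappa}
\E\|T''(\theta)\|^2=3\sigma^4\,\E\|T_{k+2}(\mu)\|^2+\sigma^2\,\E\|T_{k+1}(\mu)\|^2\le4\sigma^2K^2 .
\end{equation}

\paragraph{Running the algorithm along the curve.}
Let $D=\lceil\rho^{-2}\rceil$ and $\theta_i=i\rho/D$. For each $i$, let $X_i$ be the tensor $X$ produced by a run with shift $\sigma u_{\theta_i}$. The runs share the index $j$ and otherwise use independent randomness. The conditional law of $X_i$ given $(u,z,j)$ depends only on $(u_{\theta_i},j)$. Hence $(\sigma u_{\theta_i},z_{\theta_i},j,X_i)$ has the same law as $(\mu,z,j,X)$ in the statement of the lemma.

Apply Lemma~\ref{lem:tangent} with $V=T'(0)$ and with $W$ as in \eqref{eq:alpha}. Since $s\le m$, the expectation of the left side of \eqref{eq:tangent} is at least $\sigma^2$ times the quantity we want to bound. By \eqref{eq:beta}--\eqref{eq:kappa}, the root mean squares of $\|V\|$, $\alpha$, $\kappa$ and $\beta$ are at most
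\[
\sigma K,\qquad\rho\sigma K,\qquad2\rho\sigma K,\qquad6\rho^4\sigma K,
\]
respectively. As $\rho^{-2}\le D\le2\rho^{-2}$, Cauchy--Schwarz bounds the expectation of the right side of \eqref{eq:tangent} by
\[
15\rho^2\sigma^2K^2+12k(1+1+2+24)\rho\sigma^2K^2\le351\,k\rho\,\sigma^2K^2\le\sigma^2\eta^2M^2/4 .
\]
Dividing by $\sigma^2$ proves the lemma. \qed

\section{Guarantees for \textsc{TreeFit}}\label{sec:fit}

We now turn the weak estimates, one for each tree, into a single hypothesis.

\begin{theorem}\label{thm:fit}
Let $s\ge n$, $d,\Lambda\ge1$ and $\sigma,\epsilon\in(0,1)$. For some $C\le\exp\big((2\Lambda/\sigma\epsilon)^{2^{O(d)}}\big)$, \textsc{TreeFit} takes $Cns^3$ examples in the shift model and runs in time $Cs^{c_0}$. It outputs an arithmetic circuit $h$ with
\[
\E\big(\err(h)-\opt(\PP(d,s,\Lambda))\big)_+\le\epsilon(1+M^2).
\]
\end{theorem}

\begin{algorithm}[ht]
\DontPrintSemicolon
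\caption{\textsc{TreeFit}$(d,s,\Lambda,\epsilon)$}
Set $\eta=\epsilon\Lambda^{-2}(2d)^{-c_1d}$, for a large universal constant $c_1$.\;
\For{$k=1,\dots,d$}{
Set $r=\lceil k^2/\eta^2\rceil s$, $m=\lceil3k^2/\eta^2\rceil r$, and $Y_k=0$.\;
For each tree $\T$ on $[k]$, let $G^\T\gets$ \textsc{TangentLift}$(\T,m,\eta)$.\;
\For{$\lceil\eta^{-2}\rceil$ rounds}{
For each $\T$, let $X^\T\gets$ \textsc{Compress}$(G^\T-Y_k,\T,r,\eta)$.\;
Let $X$ be the $X^\T$ of largest norm. Put $Z=X/\|X\|$, or $Z=0$ if $X=0$.\;
$Y_k\gets(1-\eta)Y_k+\eta\Lambda Z$.\;
}
}
Let $\bar y$ be the average of $\lceil1/\eta\rceil$ fresh labels.\;
Let $\bar R_k(x)$ average $\lceil\eta^{-2}\rceil$ copies of $R_k(x)$, whose auxiliary Gaussians are drawn once and fixed.\;
Return $h(x)=\bar y+\sum_{k=1}^d\ip{Y_k}{\bar R_k(x)}/k!$.\;
\end{algorithm}

\begin{proof}
Fix $k$ and write $T=T_k(\mu)$. Let $A$ minimize $\|T-A\|$ subject to $\tn{A}_s\le\Lambda$. We follow the usual analysis of the Frank--Wolfe method \cite{FW56}, with the potential
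\[
\Psi=\|T-Y_k\|^2-\|T-A\|^2 .
\]
Note that $\|Y_k\|\le\Lambda$ at all times.

Consider one round, and put $R=T-Y_k$. Let $\omega=\max_\T\|T-G^\T\|_{\T,m}$, and let $\xi$ be the largest of the error variables from Lemma~\ref{lem:compress} in this round. Parts (a) and (b) of that lemma give
\[
\max_\T\|R\|_{\T,r}\le\|X\|+\xi+\omega,\qquad\ip{R}{Z}\ge\|X\|-\xi-\omega .
\]
By Corollary~\ref{cor:dual},
\[
\ip{R}{A}\le\Lambda\big(\ip{R}{Z}+\nu\big),\qquad\text{where }\nu=2\xi+2\omega+\eta(\|T\|+\Lambda).
\]
Bounding each maximum by a sum over trees, Theorem~\ref{thm:lift} and Lemma~\ref{lem:compress} give $\E\nu\le(2d)^{O(d)}\eta(M+\Lambda)$.

We have $\Psi\le2\ip{R}{A-Y_k}$. The potential after the round is therefore
\[
\Psi-2\eta\ip{R}{\Lambda Z-Y_k}+\eta^2\|\Lambda Z-Y_k\|^2\le(1-\eta)\Psi+2\eta\Lambda\nu+4\eta^2\Lambda^2 .
\]
The same recursion holds for positive parts. Initially $\Psi\le\|T\|^2$, and $(1-\eta)^{1/\eta^2}\le\eta$. So the final value $\Psi_k$ satisfies
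\begin{equation}\label{eq:FW}
\E(\Psi_k)_+\le(2d)^{O(d)}\eta(M+\Lambda)^2 .
\end{equation}

Let $h_0=\bar y+\sum_k\ip{Y_k}{H_k}/k!$. Its $k$th Hermite tensor is the symmetrization of $Y_k$, which is at least as close to $T_k(\mu)$ as $Y_k$ is. By Parseval's identity,
\[
\err(h_0)-\opt(\PP(d,s,\Lambda))\le(\bar y-T_0(\mu))^2+\sum_{k=1}^d(\Psi_k)_+/k! .
\]
The first term has mean at most $\eta M^2$.

By Lemma~\ref{lem:split}, $\E\|h-h_0\|_2^2\le(2d)^{O(d)}\eta^2\Lambda^2$. Also $\E\err(h_0)=O((M+\Lambda)^2)$, and
\[
\err(h)-\err(h_0)\le\|h-h_0\|_2^2+2\|h-h_0\|_2\sqrt{\err(h_0)} .
\]
Together with \eqref{eq:FW}, this bounds the expectation in the theorem by $(2d)^{O(d)}\eta(M+\Lambda)^2$. For large $c_1$ this is at most $\epsilon(1+M^2)$.

Each $Y_k$ is always a sum of at most $\lceil\eta^{-2}\rceil$ tensors in tree format, each of tree rank at most $m$. The cost bounds now follow from Theorem~\ref{thm:lift} and Lemma~\ref{lem:compress}.
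\end{proof}

\section{Networks Have Small Tree Norm}\label{sec:networks}

This section shows that Theorem~\ref{thm:fit} applies to networks with $s=n$, whatever their width.

\begin{theorem}\label{thm:approx}
Let $\sigma,\epsilon,\delta\in(0,1)$.
\begin{enumerate}
\item[(a)] There are $d,\Lambda$, depending only on $L,B,\mathbf c,\epsilon$, such that every $\mathbf c$-smooth $(L,B)$-network $f$ satisfies $\|f-p\|_2^2\le\epsilon$ for some $p\in\PP(d,n,\Lambda)$.
\item[(b)] There are $d,\Lambda$, depending only on $L,B,\sigma,\epsilon,\delta$, such that the same conclusion holds with probability at least $1-\delta$ for a network perturbed as in Theorem~\ref{thm:relu}.
\end{enumerate}
\end{theorem}

\subsection{Elementary Tensors}

Here the legs of a tensor may have different dimensions $n_1,\dots,n_k$. We write $\odot$ for the entrywise product of vectors.

\begin{definition}
A tensor $A$ is \emph{elementary} if there are a tree and matrices $K_S$ with $\|K_S\|_{\op}\le1$, the one at the root having a single row, such that $A(v_1,\dots,v_k)=w_{[k]}$, where
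\[
w_{\{i\}}=K_{\{i\}}v_i,\qquad w_S=K_S(w_{S'}\odot w_{S''}).
\]
The dimensions of the vectors $w_S$ are unrestricted. Let $\EE$ be the closed convex hull of the elementary tensors of a given shape.
\end{definition}

The next lemma is the reason that width plays no role. A single leg of small dimension below a node controls the nuclear norm at that node.

\begin{lemma}\label{lem:elementary}
Let $A$ be elementary of order $k+j$, with $k\ge1$ and $j\ge0$. Suppose that its first $k$ legs have dimension $n$ and its last $j$ legs have a common dimension, which may be arbitrary. For a standard Gaussian vector $g$ of that dimension,
\[
\E\tn{A[H_j(g)]}_n\le2k\,j^{j/2},
\]
where $0^0=1$. In particular, $\tn{A}_n\le2k$ when $j=0$.
\end{lemma}

\begin{proof}
Let $U_S$ be the matrix with $w_S=U_S\bigotimes_{i\in S}v_i$. Then $U_S=K_S\,\mathsf D\,(U_{S'}\otimes U_{S''})$, where $\mathsf D$ keeps the diagonal coordinates. By induction $\|U_S\|_{\op}\le1$. At the root, this shows that \emph{every elementary tensor has Frobenius norm at most one}.

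Each row of $\mathsf D(U_{S'}\otimes U_{S''})$ is the tensor product of the corresponding rows of $U_{S'}$ and $U_{S''}$. All these rows have norm at most one. Hence $\|U_S\|\le\min(\|U_{S'}\|,\|U_{S''}\|)$. At a leaf, $\|U_{\{i\}}\|\le\sqrt{n_i}$. So $\|U_S\|\le\sqrt n$ whenever $S$ meets $[k]$.

We can write $A_S=U_S^\top V_S$, where $V_S$ is a flattening of the elementary tensor obtained by replacing the subtree at $S$ with a single leaf carrying the identity matrix. In particular $\|V_S\|\le1$.

Now contract the last $j$ legs of $A$ with independent standard Gaussian vectors, and call the result $A'$. The flattening of $A'$ at $S\cap[k]$ is the product of the corresponding contractions of $U_S^\top$ and $V_S$. By \eqref{eq:slice}, these contractions preserve expected squared Frobenius norms. The nuclear norm of a product is at most the product of the Frobenius norms, so $\E\|A'_{S\cap[k]}\|_*\le\sqrt n$. Also $\E\|A'\|\le1$.

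The restriction of the tree to $[k]$ has $2k-1$ nodes, so $\E\tn{A'}_n\le2k$. The lemma follows from Lemma~\ref{lem:split} and Jensen's inequality.
\end{proof}

\subsection{Passing Through a Layer}

\begin{definition}
A family of tensors of a fixed order, and of varying dimensions, is \emph{tame} if for every $\eta>0$ there is a $\Lambda$ such that each member is within Frobenius distance $\eta$ of $\Lambda\EE$. A family of smooth functions is \emph{tame} if, for every $k\ge1$, the $k$th derivatives of all its members at all points form a tame family.
\end{definition}

Tame families of tensors are bounded in Frobenius norm. Tameness is preserved by expectations, by sums of boundedly many terms, and by the following operations:
\begin{enumerate}
\item[(i)] permuting the legs;
\item[(ii)] replacing an argument $v$ by $Kv$, where $K$ has bounded operator norm;
\item[(iii)] splitting a leg in two, by replacing an argument $v$ by $v\odot v'$.
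\end{enumerate}
Indeed, after scaling $K$ to have norm at most one, each operation is linear, maps elementary tensors to elementary tensors, and does not increase Frobenius norms. By (ii), a tame family of functions stays tame under composition with affine maps whose linear parts are bounded.

\begin{lemma}\label{lem:layer}
Let $G$ range over a tame family of functions, and let $\phi$ range over coordinatewise $1$-Lipschitz maps.
\begin{enumerate}
\item[(a)] If $\phi$ is required to be $\mathbf c$-smooth, then the functions $z\mapsto G(\phi(z))$ form a tame family.
\item[(b)] Fix $\sigma\in(0,1)$, and split the variables of $G$ into two blocks. Then the functions
\[
\Psi(z,w)=\E_{g\sim\N(0,I)}\,G(\phi(z+\sigma g),w)
\]
form a tame family.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the chain rule, the $k$th derivative in the directions $v_1,\dots,v_k$ is
\[
\sum_{\pi}\nabla^{|\pi|}G(\phi(z))\Big(\phi^{(|F|)}(z)\odot\bigodot_{i\in F}v_i\ :\ F\in\pi\Big),
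\]
where $\pi$ ranges over the partitions of $[k]$. Each term arises from a derivative of $G$ by (i)--(iii).

(b) The function $\Psi$ is smooth, since it is a Gaussian convolution in $z$ and all derivatives of $G$ of positive order are bounded. Classify the entries of $\nabla^k\Psi$ according to which legs carry $z$-indices and which of these indices are equal. The number of classes depends only on $k$, so it suffices to treat one.

Suppose the class has $p$ distinct $z$-indices $i_1,\dots,i_p$, with multiplicities $j_1,\dots,j_p$, and has $q$ legs in $w$. The case $p=0$ is immediate, so let $p\ge1$. Differentiate once in each $z_{i_t}$ under the expectation. This is justified by dominated convergence, since $\phi$ is Lipschitz and the indices are distinct. Let the remaining $z$-derivatives fall on the Gaussian density. The resulting entries are
\begin{equation}\label{eq:layer}
Z_{i_1\dots i_p}=\E\Big[\partial_{i_1}\cdots\partial_{i_p}\nabla_w^qG(\phi(z+\sigma g),w)\prod_{t=1}^p\phi_{i_t}'(z_{i_t}+\sigma g_{i_t})\,\frac{\He_{j_t-1}(g_{i_t})}{\sigma^{j_t-1}}\Big],
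\end{equation}
where $\He_j$ is the univariate Hermite polynomial. Set $Z_{i_1\dots i_p}=0$ when an index repeats. The part of $\nabla^k\Psi$ in this class arises from the tensor $Z$, of order $p+q$, by (i)--(iii). So it suffices to show that the tensors $Z$ are tame.

Define $Z^R$ in the same way, with each $\He_{j_t-1}(g_{i_t})$ multiplied by $\mathbf 1[|g_{i_t}|\le R]$. For fixed $R$ and $g$, the integrand is a block of $\nabla^{p+q}G$ with a bounded diagonal matrix applied to each of its first $p$ legs. To remove the repeated indices, color the $z$-coordinates independently and uniformly by a map $\chi$ into $[p]$. Then
\[
\mathbf 1[i_1,\dots,i_p\text{ are distinct}]=p^p\,\E_\chi\prod_{t=1}^p\mathbf 1[\chi(i_t)=t] .
\]
This is again an average of bounded diagonal matrices applied to the legs. Hence the tensors $Z^R$ form a tame family for each fixed $R$.

Finally, apply Cauchy--Schwarz to each entry of $Z-Z^R$ and sum the squares. Because the indices in \eqref{eq:layer} are distinct, the Gaussian factor is the same for every entry. We get
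\[
\|Z-Z^R\|^2\le\sup\|\nabla^{p+q}G\|^2\cdot\sigma^{-2k}\,\E\Big[\mathbf 1\big[\max_{t\le p}|g_t|>R\big]\prod_{t=1}^p\He_{j_t-1}(g_t)^2\Big].
\]
This tends to zero as $R\to\infty$, uniformly over the family. So the tensors $Z$ are tame.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:approx}}

We use the following observation in both parts. Suppose a family of functions $\Theta$ is uniformly Lipschitz, and that for each $k\ge1$ its Hermite tensors $\hat\Theta_k$ are tame. By Fact~\ref{fact:hermite}, for each $\epsilon'>0$ there are $d$ and $\Lambda_0$ such that every member satisfies $\|\Theta-P\|_2^2\le\epsilon'$ for some
\begin{equation}\label{eq:P}
P=\hat\Theta_0+\sum_{k=1}^d\ip{A_k}{H_k}/k!,\qquad A_k\in\Lambda_0\EE .
\end{equation}
We may take each $A_k$ symmetric, since $\EE$ is convex and invariant under permutations of the legs.

(a) The linear functions $h\mapsto\ip{a}{h}$ with $\|a\|\le B$ are tame. Applying Lemma~\ref{lem:layer}(a) once per layer shows that the $\mathbf c$-smooth $(L,B)$-networks are tame. So are their Hermite tensors $\hat f_k=\E\nabla^kf$. These networks are $B^{L+1}$-Lipschitz. The claim follows from \eqref{eq:P} and Lemma~\ref{lem:elementary} with $j=0$.

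(b) Let $\mathsf N(x,b)$ be the network with bias vector $b=(b_1,\dots,b_L)$. Put $G_L(h)=\ip{a}{h}$ and, for $\ell=L,\dots,1$,
\[
G_{\ell-1}(h,b_\ell,\dots,b_L)=\E_{g_\ell}\,G_\ell\big(\phi_\ell(W_\ell h+b_\ell+\sigma g_\ell),b_{\ell+1},\dots,b_L\big).
\]
Then $G_0(x,b)=\E_g\mathsf N(x,b+\sigma g)$. By Lemma~\ref{lem:layer}(b), the functions $G_0$ arising from all $(L,B)$-networks form a tame family, jointly in $x$ and $b$.

Fix the unperturbed biases $b$, and regard $\Theta(x,g)=\mathsf N(x,b+\sigma g)$ as a function of the standard Gaussian vector $(x,g)$. It is $B(B+1)^L$-Lipschitz. By Fact~\ref{fact:hermite}, $\hat\Theta_k$ is the $k$th derivative at the origin of
\[
(t,w)\mapsto\E_x\,G_0(x+t,b+\sigma w).
\]
These tensors are therefore tame. Take $P$ as in \eqref{eq:P}, with $\epsilon'=\epsilon\delta/2$.

For fixed $g$, let $p=P(\cdot,g)$. Write $A^{k,j}\in\Lambda_0\EE$ for the block of $A_{k+j}$ whose first $k$ legs are $x$-coordinates and whose last $j$ legs are $g$-coordinates. The generating function of the Hermite tensors factors over $x$ and $g$, so
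\[
\hat p_k=\sum_{j=0}^{d-k}\frac1{j!}A^{k,j}[H_j(g)]\qquad(1\le k\le d).
\]
Lemma~\ref{lem:elementary} and convexity give $\E_g\sum_{k=1}^d\tn{\hat p_k}_n\le(2d)^{O(d)}\Lambda_0$. Also $\E_g\|\Theta(\cdot,g)-p\|_2^2\le\epsilon\delta/2$. Two applications of Markov's inequality prove the claim, with $\Lambda=(2d)^{O(d)}\Lambda_0/\delta$. \qed

\section{Putting Everything Together}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:relu}]
The perturbation of the first layer contains a shift of the input. Since $W_1W_1^\top\preceq B^2I$, we can realize that perturbation as $W_1\mu+g'$, with independent
\[
\mu\sim\N\big(0,(\sigma/B)^2I_n\big),\qquad g'\sim\N\big(0,\sigma^2(I-W_1W_1^\top/B^2)\big).
\]
Condition on $g'$ and on the perturbations of the later layers. Then $f(x)=f_0(\mu+x)$ for a fixed network $f_0$. We are thus in the shift model with parameter $\sigma/B$. The algorithm does not need to know $\mu$. Since $f_0$ is $B^{L+1}$-Lipschitz, Gaussian concentration gives $M\le M_0$ for some $M_0=O(B^{L+1})$, whatever values we conditioned on.

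Take $d,\Lambda$ from Theorem~\ref{thm:approx}(b) with parameters $\epsilon/2$ and $\delta/2$, and let $\PP=\PP(d,n,\Lambda)$. Run \textsc{TreeFit} with $s=n$ and accuracy $\epsilon\delta/(4+4M_0^2)$. Because $\err(h)=\|f-h\|_2^2+\E\zeta^2$, we have
\[
\|f-h\|_2^2\le\inf_{p\in\PP}\|f-p\|_2^2+\big(\err(h)-\opt(\PP)\big)_+ .
\]
The first term exceeds $\epsilon/2$ with probability at most $\delta/2$. By Theorem~\ref{thm:fit} and Markov's inequality, so does the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Put $\eta=\epsilon\delta/4$. By Theorem~\ref{thm:approx}(a), every member of $\mathcal F$ is within $L^2$ distance $\eta$ of a class $\PP=\PP(d,n,\Lambda)$. Hence $\sqrt{\opt(\PP)}\le\sqrt{\opt(\mathcal F)}+\eta$. Since $\PP$ contains the constants,
\[
\opt(\PP)-\opt(\mathcal F)\le2\eta\sqrt{\opt(\PP)}\le2\eta\sqrt{\Var(y\mid\mu)} .
\]
The right side has mean at most $2\eta$. Running \textsc{TreeFit} with accuracy $\eta$ therefore gives $\E(\err(h)-\opt(\mathcal F))_+\le4\eta$. Markov's inequality completes the proof.
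\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $p\in\mathcal F$. Each row of a flattening of $\hat p_k=\E\nabla^kp$ is the image of a partial derivative of $p$ under one fixed linear map. So every flattening has rank at most $s$, and $\tn{\hat p_k}_{n+s}=\|\hat p_k\|$.

With probability at least $1-\delta/2$ we have $\Var(y\mid\mu)\le2/\delta$. The class $\mathcal F$ contains the constants, so in computing $\opt(\mathcal F)$ we may restrict to $p$ with $\err(p)\le\Var(y\mid\mu)$. On the event above, such a $p$ satisfies $\|p-T_0(\mu)\|_2\le2\sqrt{2/\delta}$. It therefore lies in $\PP(d,n+s,\Lambda)$ with $\Lambda=2\sqrt{2\,d!/\delta}$. Run \textsc{TreeFit} for this class with accuracy $\epsilon\delta/4$, and apply Markov's inequality.
\end{proof}

\end{document}
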